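\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand\R{{\mathcal R}}
\renewcommand\O{{\mathcal O}}
\newcommand\U{{\mathrm U}}
\newcommand\Ub{\overline{\mathrm U}}
\newcommand\UU{{\mathcal U}}
\newcommand\GL{{\mathrm{GL}}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\Irr{{\mathrm{Irr}}}
\newcommand\Ind{{\mathrm{Ind}}}
\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\E{{\mathbb E}}
\newcommand\m{{\mathfrak m}}
\newcommand\n{{\mathfrak n}}
\newcommand\dd{{\mathfrak d}}
\newcommand\rr{{\mathfrak r}}

\begin{document}

\title[Weil representations and character bounds]{Weil representations and uniform character bounds for classical groups over finite local rings}
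\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct every irreducible representation of the unitary group of a finite ring of odd order with involution, and of the unit group of any finite ring, from a Weil representation and a representation of a product of classical groups over finite fields. We use this to extend the exponential character bound of Larsen and Tiep to classical groups over the finite quotients of a discrete valuation ring, and to prove that these groups have at most $N^C$ irreducible characters of degree at most $N$, up to twist. The constants are independent of the rank and of the ring. Even residual characteristic is allowed for general linear groups.
\end{abstract}

\maketitle

\section{Introduction}

Weil representations were used by Tanaka \cite{T} and by Nobs and Wolfart \cite{NW} to obtain all irreducible characters of $\SL_2(\mathbb Z/p^m)$. In higher rank, Cliff, McNeilly and Szechtman \cite{CMS} decompose the Weil module of a symplectic group over a finite local principal ideal ring; Gow and Szechtman \cite{GS} compute the Weil character of an unramified unitary group; Herman and Szechtman \cite{HS} and Herman, Shau and Szechtman \cite{HSS} decompose the Weil modules of the ramified unitary groups. These modules contain very few of the irreducible characters. Others have been constructed in special situations, notably for $\GL_2$ and $\GL_3$ \cite{O,OPS} and for the regular representations of $\GL_n$ \cite{KOS,SS}. Hadas \cite{Had} and Jackson \cite{J} carry out a general Clifford reduction when the residual characteristic is large.

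More is known for groups attached to a nilpotent algebra $J$ over a finite field. Halasi \cite{Hal} proved Gutkin's assertion that each irreducible character of $1+J$ is induced from a linear character of the group of a subalgebra. Boyarchenko \cite{Bo} gave a proof based on a balanced commutator pairing, and Andr\'e \cite{An} treated algebras with involution.

Over a finite field, much of the interest of the Weil characters is that they are extremal. Their constituents have the smallest nontrivial degrees \cite{GMST}, and by Howe's formula \cite{Ho} a Weil character $\omega$ of a group of $n\times n$ matrices satisfies $|\omega(g)|=\omega(1)^{1-s/n}$, where $s$ is the rank of $g-1$. Building on their work with Guralnick on tensor powers of Weil representations \cite{GLT}, Larsen and Tiep \cite{LT} proved that all irreducible characters of finite classical groups obey a bound of this shape.

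Over rings, the estimates known to us depend on the group. Finis and Lapid \cite{FL} bound the proportion of conjugates of an element that lie in an open subgroup of a fixed $p$-adic group. Following Larsen and Lubotzky \cite{LL}, Aizenbud and Avni \cite{AA} showed that a semisimple compact $p$-adic group has $O(N^C)$ irreducible characters of degree at most $N$, with $C$ absolute, and Budur \cite{Bu} obtained $C=2$ for $\SL_n$. These are results in characteristic zero, with implied constants depending on the group.

Our setting is the following. Let $\R$ be a complete discrete valuation ring, of any characteristic, with uniformizer $\pi$ and finite residue field $F_q$ of characteristic $p$. Put $A=\R/\R\pi^m$. In the \emph{linear case}, $\U=\GL_n(A)$. In the \emph{unitary case}, $p$ is odd, $*$ is a possibly trivial involution of $\R$, $h$ is a nondegenerate hermitian or skew hermitian form on $\R^n$, and $\U$ is the isometry group of the induced form on $A^n$. This covers the symplectic, orthogonal, unramified unitary and ramified unitary groups, including those of \cite{HSS}. Let $\Ub$ be the corresponding group over $F_q$. We exclude the cases where $\Ub$ is solvable or is orthogonal with $n\leq 4$. The \emph{support} $s(g)$ of $g\in M_n(A)$ is the least rank of $\overline g-a$, where $\overline g$ is the reduction of $g$ modulo $\pi$ and $a$ runs over an algebraic closure of $F_q$.

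We first construct all irreducible characters of $\U$ (Theorem \ref{all}). Each is induced from the unitary group of a \emph{subring} of $M_n(A)$, on which it is the product of a Weil character and an irreducible character of a product of classical groups over finite fields. This part holds for arbitrary finite rings, of odd order in the unitary case. Our main result (Theorem \ref{main}) is that there is an absolute constant $c>0$ such that
$$
|\chi(g)|\leq \chi(1)^{1-c\,s(g)/n},\quad \chi\in\Irr(\U),\ g\in\U,
$$
whatever $\R$, $m$ and $n$ may be. We also prove that $\U$ has at most $N^C$ irreducible characters of degree at most $N$, up to multiplication by linear characters, with $C$ absolute (Theorem \ref{growth}). Consequently, a product of $O(n/s(g))$ random conjugates of $g$ is almost uniformly distributed on a coset of the derived subgroup (Theorem \ref{mix}). The character bound and this number of factors are optimal up to the constants.

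The orbit method is not available in this generality. Subrings take its place: since a subring is an additive group, one can estimate how often a conjugate of $g$ falls into it by additive Fourier analysis. The theorem of Larsen and Tiep is used as an input for the residue field. We do not compute the constants, and we do not classify up to conjugacy the data occurring in Theorem \ref{all}.

Conventions and standard facts are gathered in \S\ref{ring}. The Weil representations we need are built in \S\ref{weil} and shown to yield all irreducible modules in \S\ref{con}. Conjugacy classes are compared with subrings in \S\ref{orb}. Degrees are studied in \S\ref{dim} and character values in \S\ref{val}.

Characters are complex. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. Random elements are uniform and independent unless otherwise stated.

\section{Rings and forms}\label{ring}

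Let $\Lambda$ be a finite ring whose order is a power of $p$; every finite ring is a product of rings of prime power order. In the unitary case $p$ is odd, $\Lambda$ has an involution $*$, and all subrings and ideals are understood to be $*$-stable. For a subring $B$ and an additive subgroup $X$ put
$$
\U(B)=\{g\in B^\times\,|\,g^*g=1\},\quad X^-=\{x\in X\,|\,x^*=-x\}.
$$
In the linear case $\U(B)=B^\times$, $X^-=X$, and every condition involving $*$ is to be ignored.

Thus $\U(B)$ is the group of fixed points of $\iota(g)=(g^*)^{-1}$. If $N$ is a nilpotent subring without identity, we define $\U(1+N)$ likewise, and the Cayley transform gives $|\U(1+N)|=|N^-|$. An $\iota$-stable coset of a $p$-group has odd size, so it contains a fixed point. Hence fixed points lift along quotients by $\iota$-stable normal $p$-subgroups. In particular, if $J$ is the Jacobson radical of $B$, then
$$
\U(B)/\U(1+J)\cong \U(B/J).
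$$
The group $\U(B/J)$ is a product of general linear, unitary, symplectic and orthogonal groups over finite fields.

In \S\ref{weil} and \S\ref{con} the ring $\Lambda$ is arbitrary. Elsewhere $V=A^n$ and $\Lambda=M_n(A)$, with the adjoint involution of $h$, so that $\U=\U(\Lambda)$. We write $R$ for the fixed ring of $*$ in $A$, and $R=A$ in the linear case. Bars denote reduction modulo $\pi$.

We use the following standard facts about $h$. Totally isotropic subspaces of $\overline V$ lift to totally isotropic summands of $V$, and these have hyperbolic partners. A nondegenerate summand of rank $d$ has Witt index at least $d/2-1$. Any $d$ vectors lie in a free summand of rank at most $d$, hence in a nondegenerate summand of rank at most $2d$.

Let $S$ be the derived subgroup of $\Ub$. It is quasisimple and absolutely irreducible on $\overline V$, its index is prime to $p$, and $|\Ub:SZ(\Ub)|\leq 2n$. It follows that $[g,S]=S$ for every nonscalar $g\in\Ub$. By Landazuri and Seitz \cite{LaS},
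\begin{equation}\label{min}
\phi(1)\geq q^{cn}\ \text{ for } 1\neq\phi\in\Irr(S),\quad\text{so}\quad |S:H|\geq q^{cn}\ \text{ for } H<S.
\end{equation}
By Liebeck and Pyber \cite{LP},
\begin{equation}\label{cl}
|\Irr(\Ub)|\leq q^{Cn}.
\end{equation}

Every quotient of $A^n$ has a socle of dimension at most $n$. Counting composition series, we see that $A^n$ has at most $q^{n\rho}$ submodules of order $q^\rho$. By duality, it has at most $q^{n\rho}$ submodules of index $q^\rho$.

Fix a linear character $\lambda$ of $A^+$ that is nontrivial on the minimal ideal. For an additive subgroup $T$ of $M=M_{u\times v}(A)$, let $T^\perp$ consist of all $\xi\in M_{v\times u}(A)$ such that $\lambda(\tr \xi z)=1$ for every $z\in T$. Then $|T^\perp|=|M:T|$.

\begin{lemma}\label{prod}
Let $1\leq u,v,d\leq n$. For random $a\in M_{u\times d}(A)$ and $b\in M_{d\times v}(A)$,
$$
\Pr[ab\in T]=\E_{\xi\in T^\perp}|\im\xi|^{-d}\leq |M:T|^{-d/8n}.
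$$
\end{lemma}

\begin{proof}
The equality holds because $\E\,\lambda(\tr\xi ab)=\Pr[\xi a=0]=|\im\xi|^{-d}$. At most $q^{2n\rho}$ matrices $\xi$ have $|\im\xi|=q^\rho$, so the sum of $|\im\xi|^{-4n}$ over all $\xi$ is at most $4/3$. Jensen's inequality gives $\Pr[ab\in T]^{4n/d}\leq\frac43|M:T|^{-1}$, which is less than $|M:T|^{-1/2}$ unless $T=M$.
\end{proof}

\section{Schr\"odinger and Weil representations}\label{weil}

Let $B$ be a subring of $\Lambda$, let $I$ be a nilpotent ideal of $B$, and let $\zeta$ be an $\iota$-invariant linear character of $1+I$. Put
$$
B_\zeta=\{a\in B\,|\,\zeta(1+ax)=\zeta(1+xa)\text{ for all }x\in I\}.
$$
The relation used here is familiar from the description of relative $K_1$ groups.

\begin{lemma}\label{stab}
$B_\zeta$ is a subring containing $I$ and the center of $B$. Its unit group is the stabilizer of $\zeta$ in $B^\times$.
\end{lemma}

\begin{proof}
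Central elements clearly lie in $B_\zeta$. Let $a,b\in B_\zeta$ and $x\in I$. Then
$$
\zeta(1+abx)=\zeta(1+bxa)=\zeta(1+xab),
$$
so $ab\in B_\zeta$. With $y=x(1+ax)^{-1}=(1+xa)^{-1}x\in I$, we have
$$
1+(a+b)x=(1+by)(1+ax),\quad 1+x(a+b)=(1+xa)(1+yb),
$$
so $a+b\in B_\zeta$. As $\zeta(g^*)=\zeta(g)^{-1}$, also $a^*\in B_\zeta$. Replacing $x$ by $xg^{-1}$ shows that a unit $g$ is in $B_\zeta$ exactly when it fixes $\zeta$. In particular $1+I\subseteq B_\zeta$.
\end{proof}

\begin{definition}
We call $(B,I,\zeta)$ a \emph{triple} if $B_\zeta=B$.
\end{definition}

Fix a triple, let $J$ be the radical of $B$, and consider the ideal
$$
E=\{y\in J\,|\,Jy+yJ\subseteq I\}.
$$
For $x\in J$ and $y\in E$ put $\langle x,y\rangle=\zeta(1+xy)\zeta(1+yx)^{-1}$. The definition of a triple gives at once
\begin{equation}\label{bal}
\langle xa,y\rangle=\langle x,ay\rangle,\quad \langle ax,y\rangle=\langle x,ya\rangle,\quad \langle x^*,y^*\rangle=\langle x,y\rangle
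\end{equation}
for $a\in B$, and $\langle x,y\rangle=1$ if $y\in I$. The next lemma identifies this with a commutator pairing; compare \cite{Bo}.

\begin{lemma}\label{comm}
For $x\in J$ and $y\in E$, we have $\langle x,y\rangle=\zeta([1+x,1+y])$. In particular, $\langle\ ,\ \rangle$ induces an alternating biadditive pairing on $E/I$.
\end{lemma}

\begin{proof}
The commutator lies in $1+I$. Since $\zeta$ is $B^\times$-invariant, the right-hand side depends only on $y$ modulo $I$, and is multiplicative in $1+x$ and in $1+y$. Put $g=1+x$ and $z=y(1-y)^{-1}$, so that $zg\equiv y\bmod I$. Then
$$
1+zg=(1+z)(1+yx),\quad g(1+zg)g^{-1}=1+gz=(1+xy)(1+z).
$$
Hence $[g,1+zg]=(1+xy)(1+z)(1+yx)^{-1}(1+z)^{-1}$, and we apply $\zeta$.
\end{proof}

Let $I'/I$ be the radical of the pairing on $E/I$. By (\ref{bal}), $I'$ is an ideal of $B$. We call the triple \emph{complete} if $I'=I$.

\begin{prop}\label{schro}
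If $(B,I,\zeta)$ is complete, then $J^2\subseteq I$ and the pairing is nondegenerate on $J/I$. The group $\U(1+J)$ has a unique irreducible character $\theta$ lying over the restriction of $\zeta$ to $\U(1+I)$, and $\theta(1)^2=|J^-:I^-|$.
\end{prop}

\begin{proof}
Suppose $J^2\not\subseteq I$ and take $k\geq2$ maximal with $J^k\not\subseteq I$. Then $J^k\subseteq E$. If $y_1\in J$, $y_2\in J^{k-1}$ and $x\in E$, then $\langle y_1y_2,x\rangle=\langle y_1,y_2x\rangle=1$, because $y_2x\in I$. Thus $J^k\subseteq I'=I$, a contradiction. Hence $J^2\subseteq I$ and $E=J$.

In the unitary case $*$ is an isometry of the group $J/I$, which has odd order, so the pairing stays nondegenerate on $J^-/I^-\cong\U(1+J)/\U(1+I)$. The last assertion is now the Stone--von Neumann theorem.
\end{proof}

Thus, modulo the kernel of $\zeta$, the group $\U(1+J)$ is a Heisenberg group and $\theta$ is its Schr\"odinger character. The group $\U(B)$ acts on it, preserving the pairing. A \emph{Weil character} of $\U(B)$ is an extension of $\theta$ to $\U(B)$.

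\begin{prop}\label{ext}
Every complete triple has a Weil character.
\end{prop}

\begin{proof}
As in \cite{SS}, we work with a Sylow subgroup. By \cite[Corollaries 8.16 and 11.31]{I}, it suffices to extend $\theta$ to the preimage $P$ of a Sylow $p$-subgroup of $\U(B/J)$.

In the linear case, let $e_1,\dots,e_t$ be orthogonal primitive idempotents of $B$ with sum $1$. In the unitary case, lift a Witt decomposition from $B/J$ to obtain orthogonal idempotents $e_{-t},\dots,e_t$ with sum $1$ and $e_i^*=e_{-i}$, such that $e_i$ is primitive for $i\neq0$ and $e_0$ corresponds to the anisotropic part. Put
$$
\n=\sum_{i<j}e_iBe_j,\quad \dd=\sum_i e_iJe_i.
$$
We may take $P=\U(1+\n+J)$.

Split $J/I$ into its upper triangular, diagonal and lower triangular parts, each of which is $*$-stable. By (\ref{bal}), the diagonal part is nondegenerate and the other two are in duality. Hence $\U(1+\dd)$ has an irreducible representation $\theta_0$ lying over $\zeta$, of degree $|\dd^-:(\dd\cap I)^-|^{1/2}$. Inflate it to $\U(1+\dd+\n)=\U(1+\dd)\ltimes\U(1+\n)$.

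If $x\in e_iIe_j$ and $i\neq j$, then $\zeta(1+e_ix)=\zeta(1+xe_i)=1$. Thus $\zeta$ is trivial on $1+(\n\cap I)$, and $\theta_0$ acts through $\zeta$ on the intersection of its domain with $1+I$. It therefore extends to a representation of
$$
Q=\U(1+\dd+\n)\U(1+I)=\U(1+\dd+\n+I)
$$
lying over $\zeta$. The index $|P:Q|$ is the order of the lower triangular part of $J^-/I^-$. So $\Ind_Q^P\theta_0$ has degree $\theta(1)$. It lies over $\zeta$, and therefore restricts to $\theta$.
\end{proof}

\section{Construction of the irreducible $\U(\Lambda)$-modules}\label{con}

Let $(B,I,\zeta)$ be a triple that is not complete. By a \emph{successor} of it we mean a triple $(B_{\zeta'},I',\zeta')$, where $\zeta'$ is an $\iota$-invariant linear character of $1+I'$ extending $\zeta$. A complete triple is \emph{admissible} if it is reached from $(\Lambda,0,1)$ by passing to successors zero or more times. The ideal grows at each step, so this process always ends. By Lemma \ref{stab}, the subring of an admissible triple contains the center of $\Lambda$.

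\begin{theorem}\label{all}
Choose representatives $(B,I,\zeta)$ for the $\U(\Lambda)$-conjugacy classes of admissible triples, and a Weil character $\omega$ for each. Then the characters
\begin{equation}\label{chi}
\chi=\Ind_{\U(B)}^{\U(\Lambda)}(\omega\sigma),\quad \sigma\in\Irr(\U(B/J)),
\end{equation}
are irreducible, and every irreducible character of $\U(\Lambda)$ occurs exactly once among them.
\end{theorem}

\begin{proof}
Let $(B,I,\zeta)$ be any triple that is not complete. By Lemma \ref{comm}, the group $D=(1+I')/\ker\zeta$ is abelian. We claim that restriction is a bijection from the $\iota$-invariant extensions $\zeta'$ of $\zeta$ onto the irreducible characters of $\U(1+I')$ lying over $\zeta$.

This is clear in the linear case. In the unitary case, $D$ is the direct product of the subgroup $D_+$ fixed by $\iota$ and the subgroup inverted by $\iota$. The group $\U(1+I')$ maps onto $D_+$, and $\U(1+I)$ maps onto $(1+I)/\ker\zeta\subseteq D_+$. Each character of $D_+$ has a unique $\iota$-invariant extension to $D$, and the claim follows.

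The bijection is $\U(B)$-equivariant. By Lemma \ref{stab}, the stabilizer in $\U(B)$ of the restriction of $\zeta'$ is therefore $\U(B_{\zeta'})$. The Clifford correspondence \cite[Theorem 6.11]{I} shows that induction is a bijection
$$
\bigsqcup_{\zeta'}\Irr(\U(B_{\zeta'})\,|\,\zeta')\to\Irr(\U(B)\,|\,\zeta),
$$
where the successors are taken up to $\U(B)$-conjugacy.

Iterate this, starting from $(\Lambda,0,1)$. An admissible triple determines the chain leading to it, since each term is determined by the previous one and a restriction of the final character. So each class of admissible triples is reached once. For a complete triple, Propositions \ref{schro} and \ref{ext} and Gallagher's theorem \cite[Corollary 6.17]{I} show that $\sigma\mapsto\omega\sigma$ is a bijection from $\Irr(\U(B/J))$ onto $\Irr(\U(B)\,|\,\zeta)$.
\end{proof}

\begin{note}
Let $\U(\Lambda)=\GL_n(A)$. Then $J/I$ is an $F_q$-space. By (\ref{bal}) and the identity $\langle x,ax\rangle=1$ for $a\in A$, the pairing comes from an alternating $F_q$-bilinear form, so $\omega(1)$ is a power of $q$. Moreover, $\U(B/J)=\prod\GL_{n_i}(q^{d_i})$ with $\sum n_id_i\leq n$. By (\ref{chi}) and Green's degree formula, the character degrees of $\GL_n(A)$ are values at $q$ of members of a finite subset of $\mathbb Z[X]$ depending only on $n$ and $m$. That the degrees are polynomial was conjectured by Onn \cite{O}. Jackson \cite{J} proved this for each sufficiently large $p$, with rational polynomials depending on $p$.
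\end{note}

\section{Orbits}\label{orb}

From now on $\Lambda=M_n(A)$. In this section $B$ is any $A$-subalgebra of $\Lambda$, $*$-stable as always. We put $\Delta=|\Lambda:B|$ and $B^x=x^{-1}Bx$. We wish to bound the proportion of a conjugacy class of $\U$ that lies in $B$. For finite classical groups and arbitrary subgroups, bounds of this kind are due to Liebeck and Shalev \cite{LS}.

Suppose first that $n\geq20$, and put $r=\lfloor n/20\rfloor\geq n/40$. A \emph{frame} is a decomposition $V=V_{-3}\oplus\cdots\oplus V_3$ in which $V_i$ has rank $r$ for $i\neq0$ and, in the unitary case, $h(V_i,V_j)=0$ unless $i+j=0$. Put $\Lambda_{ij}=\mathrm{Hom}(V_j,V_i)\subseteq\Lambda$, so that $\Lambda_{ij}^*=\Lambda_{-j,-i}$.

Fix $\delta=\pm1$. Write $z^\sharp=z+\delta z^*$ in the unitary case and $z^\sharp=z$ in the linear case. For $i\neq\pm j$, the map $z\mapsto z^\sharp$ is injective on $\Lambda_{ij}$. Let $\n_{ij}$ be its image, and let $\m_0$ be the sum of all these $\n_{ij}$. For an additive subgroup $\m$ of $\Lambda$, set
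$$
w_x(\m)=|\m:\m\cap B^x|^{-1},\quad w(\m)=\E_{x\in\U}\,w_x(\m).
$$

\begin{lemma}\label{gen}
For every frame and every $x\in\U$, we have $w_x(\m_0)\leq\Delta^{-c}$.
\end{lemma}

\begin{proof}
Let $i\neq k$ and choose $j\notin\{0,\pm i,\pm k\}$. For $a\in\Lambda_{ij}$ and $b\in\Lambda_{jk}$ we have $a^\sharp b^\sharp=ab$. Since $B^x$ is a ring, Lemma \ref{prod} gives
$$
w_x(\m_0)^2\leq\Pr[ab\in B^x]\leq w_x(\Lambda_{ik})^{r/8n}.
$$
Likewise $w_x(\Lambda_{ij})w_x(\Lambda_{ji})\leq w_x(\Lambda_{ii})^{r/8n}$ for $j\neq0,i$. Finally, $\Delta^{-1}$ is at least the product of the $49$ numbers $w_x(\Lambda_{ik})$.
\end{proof}

\begin{lemma}\label{spread}
For every frame, we have $w(\n_{12})\leq\Delta^{-c}$.
\end{lemma}

\begin{proof}
Suppose $\m\supseteq\n_{ij}$, where $i\neq0$, and let $k\notin\{\pm i,\pm j\}$. If $k=0$, suppose also that $\m\supseteq\n_{-i,j}$. Put $\m'=\m+\n_{kj}$ and $e=8n/r\leq320$. We claim that
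\begin{equation}\label{step}
w(\m')\geq w(\m)^{1+e}.
\end{equation}

Let $H=1+\Lambda_{ki}$ in the linear case, and let
$$
H=\U(1+\Lambda_{ki}+\Lambda_{-i,-k}+\Lambda_{-i,-k}\Lambda_{ki})
$$
in the unitary case. The $\Lambda_{ki}$-component $y$ of a random $u\in H$ is uniform. For $z\in\Lambda_{ij}$ we have $zu^{-1}=z$. Also $uz=z+yz$, up to a term in $\Lambda_{-i,j}$ that can occur only if $k=0$. Thus $uz^\sharp u^{-1}\equiv(yz)^\sharp\bmod\m$.

Let $f(x)=\E_{u\in H}\,w_{xu}(\m)$. By Lemma \ref{prod},
$$
f(x)\leq\Pr[uz^\sharp u^{-1}\in B^x]\leq\Pr[(yz)^\sharp\in\m+B^x]\leq\left(\frac{w_x(\m')}{w_x(\m)}\right)^{1/e}.
$$
Hence $w_x(\m')\geq w_x(\m)f(x)^e$. Averaging first over each coset $xH$, we get $w(\m')\geq\E f^{1+e}\geq w(\m)^{1+e}$, as claimed.

The second index can be changed in the same way. In the unitary case this is because $\n_{ij}=\n_{-j,-i}$, and in the linear case we transpose the argument. Starting from $\n_{12}$, we can thus adjoin one at a time all $\n_{ij}$ with $i,j\neq0$, and then the remaining ones. The number of steps is bounded, so (\ref{step}) gives $w(\m_0)\geq w(\n_{12})^C$. Now apply Lemma \ref{gen}.
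\end{proof}

\begin{lemma}\label{frame}
Let $g\in\Lambda$ satisfy $g^*=\delta g$ and $s=s(g)\geq1$. Put $d=\min(r,\lceil s/16\rceil)$. There are a frame and additive subgroups $Y,Y'$ of $\Lambda^-$, with $(Y+Y')^2=0$, having the following property. For random $y\in Y$ and $y'\in Y'$, the element $ygy'+y'gy$ is distributed as $(ab)^\sharp$, where $a\in M_{r\times d}(A)$ and $b\in M_{d\times r}(A)$ are random and $M_r(A)$ is identified with $\Lambda_{12}$.
\end{lemma}

\begin{proof}
Consider the unitary case first. We find $u_1,v_1,\dots,u_d,v_d$, spanning a totally isotropic submodule, such that $(h(u_i,gv_j))$ is an invertible diagonal matrix.

Suppose $j<d$ pairs have been found. Place the vectors $u_i,v_i,gu_i,gv_i$ in a nondegenerate summand of rank at most $8j$, and let $W$ be its orthogonal complement, which has rank at least $12$. The compression $g_0$ of $\overline g$ to $\overline W$ is not scalar, for otherwise $s\leq16j<s$. Now $\overline W$ is spanned by isotropic vectors, and any two of these are orthogonal to a third, independent one. So some nonzero isotropic $v\in\overline W$ is not an eigenvector of $g_0$. As $v^\perp$ is spanned by isotropic vectors, one of them, say $u$, satisfies $\overline h(u,g_0v)\neq0$. We lift $u,v$ to a totally isotropic submodule of $W$ to obtain the next pair.

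In the same way, choose a totally isotropic summand $V_1$ of rank $r$ orthogonal to all $u_i,v_i,gu_i,gv_i$. These vectors, together with $V_1$ and $gV_1$, lie in a nondegenerate summand of rank at most $12r$. Choose a totally isotropic summand $V_{-2}$ of rank $r$ in its orthogonal complement, and complete $V_1,V_{-2}$ to a frame. For $x_i\in V_1$ and $x_i'\in V_{-2}$ put
$$
\alpha=\sum_i x_i\,h(u_i,-),\quad \beta=\sum_i v_i\,h(x_i',-).
$$
Let $Y$ consist of all $y=\alpha-\alpha^*$ and $Y'$ of all $y'=\beta-\beta^*$. Our orthogonality relations give $(Y+Y')^2=0$ and
$$
ygy'=\alpha g\beta=\sum_i x_i\,h(u_i,gv_i)\,h(x_i',-).
$$
Since $y'gy=\delta(ygy')^*$, the required property holds.

In the linear case, choose $v_1,\dots,v_d$ so that the $2d$ vectors $v_i,gv_i$ are part of a basis. This is possible: if $j<d$ such pairs could not be extended, then the compression of $\overline g$ to a complement of their span would be scalar, giving $s\leq4j<s$. Let $V_1$ be spanned by $r$ further basis vectors, and let $f_i$ be the coordinate functional of $gv_i$. Let $Q$ be a summand of rank $r$ of the dual of $V$ that annihilates $V_1$, $gV_1$ and all $v_i$. Complete $V_1$ to a frame in which $Q$ annihilates every $V_i$ with $i\neq2$. Take $y=\sum x_if_i$ and $y'=\sum v_if_i'$, with $x_i\in V_1$ and $f_i'\in Q$. Then $(Y+Y')^2=0$, $y'gy=0$ and $ygy'=\sum x_if_i'$.
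\end{proof}

For small $n$ we shall use an element $z_0\in\Lambda^-$ with $z_0^2=0$ and $\overline{z_0}\neq0$. It exists because the Witt index is positive, and is at least $2$ when $\Ub$ is orthogonal. We have $1+Rz_0\subseteq\U$, and the conjugates of $1+\overline{z_0}$ generate $S$.

\begin{theorem}\label{fix}
For all $n$ and all $g\in\U$, we have
$$
\Pr_{x\in\U}[g\in B^x]\leq\Delta^{-c\,s(g)/n}.
$$
\end{theorem}

\begin{proof}
We may assume $s(g)\geq1$ and $B\neq\Lambda$.

Suppose $n\geq20$. In the unitary case one of $g\pm g^*$ has support at least $s(g)/2$, and it lies in $B^x$ whenever $g$ does. So it suffices to bound the probability $P$ in question for $g$ as in Lemma \ref{frame}. For $y\in Y+Y'$ we have $1+y\in\U$, so
$$
g(y)=(1+y)g(1-y)=g+yg-gy-ygy
$$
is a $\U$-conjugate of $g$. Take random $x\in\U$, $y_0,y_1\in Y$ and $y_0',y_1'\in Y'$. By two applications of the Cauchy--Schwarz inequality, the four elements $g(y_i+y_j')$ all lie in $B^x$ with probability at least $P^4$. Their alternating sum is $-(ygy'+y'gy)$, where $y=y_1-y_0$ and $y'=y_1'-y_0'$. Lemmas \ref{frame} and \ref{prod} and Jensen's inequality give
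$$
P^4\leq\E_x\Pr[(ab)^\sharp\in B^x]\leq\E_x\,w_x(\n_{12})^{d/8n}\leq w(\n_{12})^{d/8n}.
$$
As $d\geq s(g)/40$, Lemma \ref{spread} finishes this case.

Suppose $n<20$. Let $A\pi^j$, with $1\leq j\leq m$, be the annihilator of $\Lambda/B$. Then $\Delta\leq q^{jn^2}$, so it suffices to bound the probability by $q^{-cj}$. Choose an $A$-linear surjection $\xi:\Lambda\to A/A\pi^j$ vanishing on $B$.

Let $\Sigma$ be the span of the $S$-conjugates of $\overline g$. There are $\U$-conjugates $z_1,\dots,z_N$ of $z_0$, with $N\leq n^2$, such that $\Sigma$ is spanned by the reductions of
$$
g_t=u_tgu_t^{-1},\quad u_t=(1+t_Nz_N)\cdots(1+t_1z_1),\quad t\in R^N.
$$
Indeed, as long as this span is not $S$-stable, one more factor enlarges it. The algebra generated by $\Sigma$ contains $[\overline g,S]=S$, so it is $M_n(F_q)$. Hence, for each $x\in\U$, there is $e$ with $1\leq e\leq n^2$ such that
$$
F=\xi(x\,g_{t^{(1)}}\cdots g_{t^{(e)}}\,x^{-1})
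$$
takes a unit value. This is a polynomial of degree at most $2$ in each of at most $M=n^4$ variables, and $\Pr_t[g_t\in B^x]^e\leq\Pr[F=0]$. It remains to show that $\Pr[F=0]\leq q^{-cj}$.

Let $v$ be the valuation of $\R$, and lift $F$ to $\R$. Suppose a polynomial $f$ of degree at most $2$ in one variable has a coefficient of valuation $v_0$. By Lagrange interpolation, the set where $v(f)\geq v_0+j/M$ is covered by two sets of the form $v(t-t_0)\geq j/2M$. A random element of the fixed ring falls in one of them with probability at most $2q^{-j/4M}$. Substituting the variables of $F$ one at a time, we obtain $\Pr[F=0]\leq2Mq^{-j/4M}$. This suffices unless $q^j$ is bounded. In that case we use $\Pr[F=0]\leq1-q^{-M}$, which holds because $F$ takes a unit value.
\end{proof}

\section{Dimensions of the irreducible $\U$-modules}\label{dim}

Let $\chi\in\Irr(\U)$ be written as in (\ref{chi}). Then $B$ is an $A$-subalgebra, and we keep the notation $\Delta=|\Lambda:B|$.

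\begin{lemma}\label{size}
We have $\pi B\subseteq I$, $\omega(1)\leq\Delta$ and
$$
\Delta^c\leq|\U:\U(B)|\leq\Delta^C.
$$
If $B\neq\Lambda$ then $\Delta\geq q^{n/2}$. If $\chi$ is not linear then $\chi(1)\geq q^{cn}$.
\end{lemma}

\begin{proof}
For $x\in J$ and $a\in B$ we have $\langle x,\pi a\rangle=\langle ax,\pi\rangle=1$, so $\pi B\subseteq I$. The nilpotent ideal $\overline J$ is orthogonal to $\overline B$ under the trace form of $M_n(F_q)$. Hence $|\overline J|\leq\Delta$ and $|B:J|=|\overline B:\overline J|\geq q^{n^2}\Delta^{-2}$. Since $|B:\pi B|\leq q^{n^2}$, we get $\omega(1)^2\leq|J:\pi B|\leq\Delta^2$.

If $\xi\in B^\perp$ then $\xi B\subseteq B^\perp$, whence
\begin{equation}\label{rank}
|\im\xi|^n=|\xi\Lambda|\leq\Delta\,|\xi B|\leq\Delta^2.
\end{equation}
Suppose $B\neq\Lambda$. Then (\ref{rank}) gives $\Delta\geq q^{n/2}$. By Nakayama's lemma $\overline B\neq M_n(F_q)$, so $S\not\subseteq\overline B$, and $|\U:\U(B)|\geq q^{cn}$ by (\ref{min}). If instead $B=\Lambda$, then $\chi(1)=\sigma(1)$ with $\sigma\in\Irr(\Ub)$. The last assertion follows in both cases.

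It remains to compare the two indices when $B\neq\Lambda$. The group $\U(B/J)$ has at most $n$ classical factors. By the order formulas, the order of each is within a factor $4$ of the order of its Lie algebra. Hence $|\U:\U(B)|$ is within a factor $16^n$ of $|\Lambda^-:B^-|$. By the lower bounds just proved, this factor is harmless. Clearly $|\Lambda^-:B^-|\leq\Delta$, so we need only show that $\Delta\leq|\Lambda^-:B^-|^C$.

For $n\geq20$ this follows from Lemma \ref{gen} with $\delta=-1$. For $n<20$, let $a$ be the length of the $R$-module $\Lambda^-/B^-$, so that $|\Lambda^-:B^-|\geq q^{a/2}$ and $\pi^{2a}\Lambda^-\subseteq B$. Products of at most $n^2$ conjugates of $z_0$ span $\Lambda$ over $A$. Therefore $\pi^{2an^2}\Lambda\subseteq B$ and $\Delta\leq q^{2an^4}$.
\end{proof}

Let $\UU$ be the compact group defined like $\U$, but over $\R$. Its continuous irreducible characters are those of the groups $\U$, as $m$ varies.

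\begin{theorem}\label{growth}
Up to multiplication by linear characters, $\UU$ has at most $N^C$ continuous irreducible characters of degree at most $N$. The same holds for each $\U$.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since a linear character of $\UU$ relating two characters of $\U$ factors through $\U$.

Let $\chi$ be nonlinear of degree at most $N$, and write it as in (\ref{chi}) for some $m$. By Lemma \ref{size}, both $q^n$ and $\Delta$ are at most $N^C$. In this proof we pull $\Lambda$, $B$, $I$ and $\zeta$ back to $M_n(\R)$. We write $v,w$ for columns and $v',w'$ for rows over $\R$, and we put $D=\Delta^{2/n}$.

By Lemma \ref{prod} and (\ref{rank}), $\Pr[vw'\in B]\geq1/D$. So the set of $w'$ for which $\{v\,|\,vw'\in B\}$ has index at most $2D$ has measure at least $1/2D$. The same is true of the set of $w$ for which $\{v'\,|\,wv'\in B\}$ has index at most $2D$. Choose $w'$ and $w$ in these sets so that the valuation $j$ of $\tau=w'w$ is least. The two sets span lattices of index at most $2D$ that pair into $\R\pi^j$, so a Gram determinant gives $q^{jn}\leq4D^2$. Put
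$$
W=\{v\,|\,vw'\in B\},\quad W'=\{v'\,|\,wv'\in B\}.
$$
Let $\rr$ be the lattice spanned by all $\pi\tau vv'$ with $v\in W$ and $v'\in W'$. Then $\rr^2\subseteq\pi\rr$ and
$$
|\pi\Lambda:\rr|\leq q^{jn^2}(2D)^{2n}\leq(2D)^{4n}\leq N^C.
$$
The lattices $\tau W$ and $W'$ have index at most $(2D)^3$ and determine $\rr$. By the count of submodules in \S\ref{ring}, only $N^C$ lattices $\rr$ can arise as $\chi$ varies.

The determinant is injective on $\Gamma=(1+I)\cap(1+\pi\R ww')$. So there is a continuous character $\alpha$ of $\R^\times$ such that $\zeta=\alpha\circ\det$ on $\Gamma$. Given $v\in W$ and $v'\in W'$, let $a=vw'\in B$ and $x=\pi wv'\in I$. Then $ax=\pi\tau vv'$, so $\rr\subseteq I$. Moreover $1+xa\in\Gamma$, so
$$
\zeta(1+ax)=\zeta(1+xa)=\alpha(\det(1+xa))=\alpha(\det(1+ax)).
$$
Since $\rr^2\subseteq\pi\rr$, the elements $1+ax$ generate $1+\rr$ topologically. Hence $\zeta=\alpha\circ\det$ on $1+\rr$, and the representation with character $\chi\cdot(\alpha\circ\det)^{-1}$ has a nonzero vector fixed by $H=\UU\cap(1+\rr)$.

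It remains to count the irreducible representations of degree at most $N$ with a nonzero $H$-fixed vector, for a given $H$. Let $K=\UU\cap(1+\pi\Lambda)$. Each of them lies over one of the at most $|K:H|\leq N^C$ irreducible constituents $\eta$ of $\Ind_H^K1$, and the stabilizer $\UU_\eta$ has index at most $N$. The number of irreducible characters over $\eta$ is at most the class number of $\UU_\eta/K$, which is at most $N|\Irr(\Ub)|$. By (\ref{cl}), this is at most $N^C$.
\end{proof}

\section{Character values}\label{val}

We write $\hat\chi=\chi/\chi(1)$. Recall that if $\chi$ is irreducible, then $\hat\chi(g_1)\cdots\hat\chi(g_\ell)$ is the mean of $\hat\chi$ on products of random conjugates of $g_1,\dots,g_\ell$.

The theorem of Larsen and Tiep \cite[Theorem A]{LT} states that, for every finite quasisimple group $G$ of Lie type, every $\phi\in\Irr(G)$ and every $y\in G$,
\begin{equation}\label{lt}
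|\phi(y)|\leq\phi(1)^{1-c\log|y^G|/\log|G|}.
\end{equation}
We first transfer this from $S$ to $\Ub$.

\begin{lemma}\label{field}
If $\phi\in\Irr(\Ub)$ and $g\in\Ub$, then $|\hat\phi(g)|\leq\phi(1)^{-c\,s(g)/n}$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is nonlinear and $g$ is nonscalar. Then $|\hat\phi(g)|<1$, because $[g,S]=S$. So we may disregard finitely many groups $\Ub$. By (\ref{min}), we may thus assume that the class $X$ of $g$ in $\Ub$ has at least $(n+1)^2$ elements.

Apply Theorem \ref{fix} with $m=1$ and $B=F_q[y]$. It shows that the class of any $y\in\Ub$ has at least $q^{cn\,s(y)}$ elements. On passing from $\Ub$ to $S$, class sizes and character degrees drop by a factor of at most $2n$. By (\ref{min}), this only affects the constants in the exponents. Hence (\ref{lt}) gives
$$
|\hat\phi(y)|\leq\phi(1)^{-c\,s(y)/n}=q^{-3n\,s(y)\kappa},\quad y\in S,
$$
where $\kappa\leq 1$ is defined by $q^{3n\kappa}=\phi(1)^{c/n}$.

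For $t\geq1$, at most $q^{1+2nt}$ matrices over $F_q$ have support at most $t$. This is trivial if $t\geq n/2$, and otherwise the eigenvalue defining the support is unique, so it lies in $F_q$. Also $S$ has at most $n$ scalars. Thus $\sum_{y\in S}q^{-3n\,s(y)}\leq n+1$. As $g^{-1}X\subseteq S$, Jensen's inequality yields
$$
|\hat\phi(g)|^2=\E_{y\in g^{-1}X}\,\hat\phi(y)\leq\left(\frac{n+1}{|X|}\right)^{\kappa}\leq|X|^{-\kappa/2}.
$$
The lemma follows from $|X|\geq q^{cn\,s(g)}$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that
$$
|\chi(g)|\leq\chi(1)^{1-c\,s(g)/n}
$$
for every group $\U$ as in the Introduction, every $\chi\in\Irr(\U)$ and every $g\in\U$.
\end{theorem}

\begin{proof}
Write $\chi$ as in (\ref{chi}). We may assume that $s=s(g)\geq1$ and $\chi(g)\neq0$. If $B=\Lambda$, then $\omega$ is linear by Lemma \ref{size}, and Lemma \ref{field} applies to $\sigma$.

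Suppose $B\neq\Lambda$. The formula for an induced character and Theorem \ref{fix} give
\begin{equation}\label{one}
|\hat\chi(g)|\leq\Pr_x[g\in B^x]\leq\Delta^{-cs/n}.
\end{equation}

We next account for $\sigma$. Since $B\cap\pi\Lambda\subseteq J$, we may view $\sigma$ as an irreducible character of the image $H$ of $\U(B)$ in $\Ub$. Let $F$ be the function on $\Ub$ equal to $|\hat\sigma|$ on $H$ and to $0$ elsewhere. Its mean is at most $1/\sigma(1)$, by the Cauchy--Schwarz inequality. Moreover,
$$
|\hat\chi(y)|\leq\E_{x\in\Ub}\,F(x\overline yx^{-1}),\quad y\in\U.
$$

By Lemma \ref{field}, there is a positive integer $\ell\leq Cn/s$ such that $|\hat\phi(\overline g)|^\ell\leq\phi(1)^{-2}$ for all $\phi\in\Irr(\Ub)$. Let $y$ be a product of $\ell$ random conjugates of $g$. The law of $\overline y$ is invariant under conjugation. By (\ref{cl}) and Lemma \ref{size}, its density with respect to the uniform law is at most
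$$
\sum_{\phi}\phi(1)^2|\hat\phi(\overline g)|^\ell\leq|\Irr(\Ub)|\leq\Delta^C.
$$
Therefore
\begin{equation}\label{two}
|\hat\chi(g)|^\ell=|\E\,\hat\chi(y)|\leq\E\,F(\overline y)\leq\Delta^C/\sigma(1).
\end{equation}
Using Lemma \ref{size}, then (\ref{two}), and then (\ref{one}), we conclude that
$$
\chi(1)\leq\Delta^C\sigma(1)\leq\Delta^C|\hat\chi(g)|^{-\ell}\leq|\hat\chi(g)|^{-Cn/s}.\qedhere
$$
\end{proof}

Let $\U'$ be the derived subgroup of $\U$.

\begin{theorem}\label{mix}
Let $g\in\U$ be nonscalar modulo $\pi$, and let $y$ be a product of $\ell\geq Cn/s(g)$ random conjugates of $g$. Then
$$
\big|\,|\U'|\Pr[y=u]-1\,\big|\leq q^{-n}\quad\text{for every }u\in g^\ell\U'.
$$
In particular, every element of $g^\ell\U'$ is a product of $\ell$ conjugates of $g$.
\end{theorem}

\begin{proof}
We have $|\U|\Pr[y=u]=\sum_\chi\chi(1)\hat\chi(g)^\ell\chi(u^{-1})$. The linear characters contribute $|\U:\U'|$. The other characters fall into classes under multiplication by linear characters, each with at most $|\U:\U'|$ members. By Lemma \ref{size} and Theorems \ref{growth} and \ref{main}, their contribution is at most
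$$
|\U:\U'|\sum_{N\geq\max(2,\,q^{cn})}N^{C+2-c\ell s(g)/n}
$$
in absolute value. The sum is at most $q^{-n}$ once $\ell s(g)/n$ exceeds a suitable absolute constant.
\end{proof}

\begin{note}
A product of $\ell$ conjugates of $g$ has support at most $\ell s(g)$, and $|S|\geq q^{cn^2}$. By the count in the proof of Lemma \ref{field}, such products cannot fill a coset of $\U'$ unless $\ell\geq cn/s(g)$. Thus, for every $g$ that is nonscalar modulo $\pi$, the number of factors in Theorem \ref{mix} and the exponent in Theorem \ref{main} are best possible up to the value of the constants.
\end{note}

\end{document}
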